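\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\La}{\Lambda}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\Nm}{\mathsf{N}}
\newcommand{\eps}{\varepsilon}
\newcommand{\muhom}{\mu\mathit{hom}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Cone}{Cone}
\DeclareMathOperator{\Sh}{Sh}
\DeclareMathOperator{\Loc}{Loc}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{A sphere theorem for Lagrangian submanifolds of the quadric}
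\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction.}

Floer theory puts strong restrictions on the homology of a Lagrangian submanifold with large minimal Maslov number. It says much less about the diffeomorphism type, since homology does not distinguish an exotic sphere from the round one. The complex quadric is a basic test case. Biran and Cornea proved that, in a quadric of even complex dimension $n$, a Lagrangian $L$ with $H_1(L;\Z)=0$ has the $\Z/2$-homology of a sphere. They suggested the conjecture that such an $L$ is always diffeomorphic to a sphere \cite[\S6.3.3]{BC}.

Our aim is to prove this conjecture for all $n\neq4$ with $n\not\equiv1\pmod 4$, and to prove it up to homeomorphism for all $n$. In particular, none of Milnor's exotic $7$-spheres is a Lagrangian submanifold of the quadric.

The known restrictions on smooth structures of Lagrangian spheres concern exact situations, above all cotangent bundles, where generating functions are available. A Lagrangian in the quadric bounds holomorphic disks, and we know no way of moving it off a hyperplane section. We use its Legendrian lift to the cosphere bundle of $S^{n+1}$ instead. The periodicity of the geodesic flow produces a sheaf microsupported on this lift with no higher self-extensions. Such a sheaf lifts to the sphere spectrum, and the lift can be realized by a generating function. The smooth structure is then determined by two computations, one of a framed bordism class and one of a signature.

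The results are stated, and compared with earlier work, in \S\ref{S:main}. The sheaf is constructed in \S\ref{S:sheaf}, which suffices for the topological statement. Sections \ref{S:gf}, \ref{S:framed} and \ref{S:sign} deal with generating functions, framed bordism and the signature. They are independent of one another and are combined in \S\ref{S:proof}, which the reader may prefer to look at first. Applications are in \S\ref{S:appl}.

\section{Main statements.}\label{S:main}

\subsection{The sphere theorem.}
Let $Q=\{\zeta_0^2+\dots+\zeta_{n+1}^2=0\}\subset\mathbb{C}P^{n+1}$, $n\ge2$, with the Fubini--Study form. Lagrangians are closed, connected and embedded.

\begin{thm}\label{T:main}
Let $L\subset Q$ be a Lagrangian submanifold with $H_1(L;\Z)=0$.
\begin{itemize}
\item[i.] $L$ is homeomorphic to $S^n$.
\item[ii.] If $n\neq4$ and $n\not\equiv1\pmod4$, then $L$ is diffeomorphic to $S^n$.
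\end{itemize}
\end{thm}

Point i also gives a diffeomorphism for $n=5$ and $n=61$, where there are no exotic spheres. We do not settle the smooth question for $n=4$ or for the other $n\equiv1\pmod4$.

Put $B=S^{n+1}$. The map $S^*B\to Q$, $(b,v)\mapsto[b+iv]$, is a circle bundle whose fibres are the orbits of the geodesic flow. The contact form is a connection on it, and this connection is flat over $L$. Since $H_1(L;\Z)=0$, the holonomy is trivial, so $L$ lifts diffeomorphically to a Legendrian $\La\subset S^*B$. Its image $\La_s$ under the time $s$ flow satisfies
\begin{equation}\label{E:gap}
\La_s\cap\La=\emptyset\quad(0<s<2\pi),\qquad\La_{2\pi}=\La .
\end{equation}
Theorem \ref{T:main} is a consequence of the next two statements. The terminology is recalled in \S\ref{Sb:conv}.

\begin{thm}\label{T:sheaf}
Let $n\ge3$. Then $\La$ is a homotopy sphere, and there is a constructible sheaf $\cF$ over $\Z$ on $B$, simple along $\La$, with
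\begin{equation}\label{E:exc}
\Hom(\cF,\cF)\cong\Z,\qquad\chi\bigl(\Gamma(B;\cF)\bigr)=\pm1 .
\end{equation}
\end{thm}

\begin{thm}\label{T:leg}
Let $n\ge6$, $n\not\equiv1\pmod4$, and let $\La\subset S^*B$ be any Legendrian homotopy sphere. If there is a constructible sheaf over $\Z$ that is simple along $\La$ and satisfies \eqref{E:exc}, then $\La$ is diffeomorphic to $S^n$.
\end{thm}

Apart from \cite{BC}, the closest results on the quadric are those of Smith \cite{Sm} and Evans--Lekili \cite{EL} on generation of the Fukaya category by the real sphere. Konstantinov and Smith \cite{KoS} proved an analogue of point i in $\mathbb{C}P^n$, up to homotopy equivalence. Our use of local systems to control $\pi_1$ follows them and Damian \cite{Da}. The rank argument in Lemma \ref{L:tail} is in the spirit of \cite{FSS}.

An exact Lagrangian in $T^*S^n$ can be rescaled into $Q$. In this special case, Abouzaid \cite{Ab} and Ekholm--Kragh--Smith \cite{EKS} showed that for odd $n$ it bounds a parallelizable manifold. For general $n$ its class in the Kervaire--Milnor quotient $\Theta_n/bP_{n+1}$ is a multiple of the Hopf element \cite{AACK,PS,AG}. These results do not concern the subgroup $bP_{n+1}$.

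Several of our tools come from elsewhere. The use of sheaves and prequantization to study a closed symplectic manifold goes back to Tamarkin \cite{Ta}. Doubling is due to Guillermou \cite{Gu} for sheaves and to Abouzaid--Courte--Guillermou--Kragh \cite{ACGK} for generating functions. The principle that sheaves of spectra classify generating functions is due to Courte and Shende \cite{CS}. Proposition \ref{P:real} is an existence statement of this kind, and we prove it directly. The trace in \S\ref{S:framed} is the first layer of the cyclotomic trace, as described in \cite{CLMPZ}. The duality in \S\ref{S:sign} is a sheaf version of Sabloff duality \cite{EES}.

\subsection{Conventions and facts about sheaves.}\label{Sb:conv}
Coefficients are a field, $\Z$, or the sphere spectrum $\Sp$. All functors are derived. Truncations and connectivity refer to the homological grading. The microsupport of a sheaf on $M$ is regarded as a subset of $S^*M$, and $\Sh_\La(M)$ is the category of sheaves microsupported in $\La$. Constructible sheaves have perfect stalks. A sheaf is \emph{simple along} a Legendrian $\La$ if its microsupport is $\La$ and its microstalks are shifts of the coefficient ring.

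Legendrians are tacitly put in general position, so the front is Whitney stratified and the front projection is finite and generically injective. A small perturbation preserves \eqref{E:gap}. For $F\in\Sh_\La(M)$, the cone of any generization map between stalks is a finite extension of shifted microstalks. The number of terms and the shifts are bounded in terms of $\La$.

We use the following facts. See \cite{NS,KL} for coefficients in $\Sp$ and for stalks of infinite rank.
\begin{itemize}
\item[(a)] \cite{GKS} A compactly supported contact isotopy acts on sheaves by equivalences and moves microsupports accordingly. A family of sheaves whose microsupport follows the isotopy is the orbit of any of its members. A non-negative isotopy gives continuation maps. We write $T_s$ for the action of the Reeb flow.
\item[(b)] \cite{KS} If a family $F_s$ is supported in a fixed compact set, and its microsupport stays disjoint from that of $F'$, then $\Hom(F_s,F')$ is independent of $s$.
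\item[(c)] \cite{KS,KL} For constructible $F$ there is an exact triangle
\[F^\vee\otimes F\to\mathcal{H}om(F,F)\to\pi_*\muhom(F,F),\]
where $\pi:S^*M\to M$. For $F,F'\in\Sh_\La(M)$ with $F$ compactly supported, and for small $\eps>0$, we have $\Hom(T_{-\eps}F,F')\cong\Hom(F,F')$ and an exact triangle
\[\Hom(T_\eps F,F')\to\Hom(F,F')\to\Gamma(\La;\muhom(F,F')).\]
\item[(d)] \cite{Gu,KL} Work over a field or $\Z$. Assume that the Maslov class of $\La$ vanishes and that, unless the characteristic is $2$, so does its relative class $w_2$. Microlocalization is then a colimit preserving functor $\mu:\Sh_\La(M)\to\Loc(\La)$ to locally constant sheaves, and $\Gamma(\La;\muhom(F,F'))=\Hom(\mu F,\mu F')$. Every $A\in\Loc(\La)$ has a \emph{double} $D_\eps$. It is supported near the front, has microlocalizations $A$ along $\La$ and $A[-1]$ along $\La_\eps$ and no other microsupport, and satisfies $\Hom(D_\eps,F')\cong\Hom(A,\mu F')$ for $F'\in\Sh_\La(M)$.
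\item[(e)] \cite{Jin} If a sheaf over $\Sp$ is simple along $\La$, then the stable Gauss map $\La\to U/O$ becomes null-homotopic after composition with the delooped $J$-homomorphism.
\end{itemize}

\section{The sheaf of a Lagrangian in the quadric.}\label{S:sheaf}

In this section $n\geq3$ and $\La$ is the lift of $L$. The coefficient ring $k$ is $\mathbb{F}_2$ or, if $L$ is spin, any field or $\Z$. Since $H^1(L;\Z)=0$, fact (d) applies. Put $T=T_{2\pi}$.

\subsection{One turn of the geodesic flow.}

\begin{lem}\label{L:turn}
The functor $T$ shifts microstalks by $[2n]$, and for $F,F'\in\Sh_\La(B)$ there is an exact triangle
\begin{equation}\label{E:turn}
\Hom(TF,F')\to\Hom(F,F')\to\Hom(\mu F,\mu F').
\end{equation}
The functor $\mu$ has a left adjoint $\nu$, and the cone of the unit $A\to\mu\nu A$ has the same stalks as $A[2n-1]$. The functor $\nu$ lowers connectivity by at most a constant, and $\nu A$ is constructible if $A$ has perfect stalks.
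\end{lem}

\begin{proof}
In time $2\pi$ the flow carries each Legendrian tangent plane around a loop, whose Maslov index does not depend on the plane. The shift can therefore be computed on a skyscraper sheaf. For $0<s\le\pi$ we have $T_sk_b=k_U[n+1]$, where $U$ is the open ball of radius $s$ about $b$. For $s=\pi$ this equals $k_{-b}[n]$ modulo a constant sheaf. So a full turn gives $[2n]$.

By \eqref{E:gap}, (b) and (c), we have $\Hom(T_\eps F,F')\cong\Hom(T_{2\pi-\eps}F,F')\cong\Hom(TF,F')$. This gives \eqref{E:turn}.

Cut off the geodesic flow near $\La$. This carries the double $D_\eps$ of $A$, by a non-negative isotopy, to sheaves $D_s$ microsupported in $\La\cup\La_s$, for $\eps\le s<2\pi$. Let $\nu A$ be their colimit. It is microsupported in $\La$, and $\Hom(\nu A,F')\cong\Hom(A,\mu F')$ by (b) and (d).

The stalk of $D_s$ at a point off the front of $\La$ is eventually constant in $s$. Take a short segment crossing this front at a generic point. For $s$ near $2\pi$ the segment meets two sheets. In the direction of the generization maps, these are $\La$, with microstalk $A$, and then $\La_s$, with microstalk $A[-1][2n]$. This computes the cone of the unit. Finally, a generic point of $B$ is crossed by the moving front only finitely often. So the stalk of $\nu A$ there is a finite extension of shifted stalks of $A$, and the last two assertions follow.
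\end{proof}

\begin{lem}\label{L:FE}
For every local system $E$ of $k$-modules on $\La$ there is a sheaf $F_E\in\Sh_\La(B)$ with $\mu F_E=E$ and with $\Hom(F_E,P)=0$ for all locally constant $P$. These properties determine $F:=F_k$ up to isomorphism. It is bounded below and has constructible homology sheaves. There is a class $t\in\Ext^{2n}(F,F)$ such that
\begin{equation}\label{E:QH}
\Ext^*(F,F_E)\cong H^*(\La;E)\otimes k[t]
\end{equation}
as $k[t]$-modules. In degrees at most $n$ this isomorphism is induced by $\mu$.
\end{lem}

Formula \eqref{E:QH} is the counterpart of the positive quantum homology of \cite{BC}. We do not need a comparison of the two.

\begin{proof}
Put $F^0=\nu E$ and $F^j=\Cone(\nu A_j\to F^{j-1})$, where $A_j=\tau_{\ge1}\mu F^{j-1}$. The map $\mu\nu A_j\to\mu F^{j-1}$ factors through $A_j$, and the unit splits the resulting map $\mu\nu A_j\to A_j$. By Lemma \ref{L:turn} and induction, $A_j$ is $j$-connective and $H_0(\mu F^j)=E$. Let $F_E$ be the colimit. It has no maps to locally constant sheaves, because $\mu$ kills them. For $E=k$ the finiteness assertions follow from Lemma \ref{L:turn}.

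Suppose $\mu F'$ is concentrated in degree $0$. By adjunction, $\Ext^{<0}(F,F')=0$, and every map $k\to\mu F'$ is induced by a map $F\to F'$. If $\mu F'=k$, we obtain a map whose cone is locally constant. If moreover $F'$ has no maps to locally constant sheaves, then neither does this cone, so it is zero. This proves uniqueness.

Rank one local systems on $\La$ are trivial, so $TF\cong F[2n]$. Let $t$ be the continuation map $F\to TF$. In \eqref{E:turn} with $F'=F_E$, the connecting map goes from $H^i(\La;E)$, $i\le n$, to $\Ext^{i+1-2n}(F,F_E)=0$. This proves \eqref{E:QH}.
\end{proof}

\subsection{The locally constant tail.}
Locally constant sheaves on $B$ are modules over $C_*(\Omega B)\simeq k[u]$, where $u$ has homological degree $n$. Let $\cU$ be the free module of rank one. The cone of $u:\cU[n]\to\cU$ is $k_B$.

The microstalks of $F$ are bounded, so its homology sheaves are locally constant in high degrees. For large $j$ we obtain a triangle
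\begin{equation}\label{E:tail}
P\xrightarrow{\ \iota\ }F\to\cF,\qquad P=\tau_{>j}F,\quad\cF=\tau_{\le j}F,
\end{equation}
where $P$ is locally constant and $\cF$ is constructible and simple along $\La$. Since $\Hom(F,k_B)=0$, the complex $\Hom(P,k_B)$ is bounded. It is dual to the cone of $u$ acting on a stalk of $P$. Hence $u$ is an isomorphism in high degrees. We increase $j$ so that this holds in all degrees above $j$.

\begin{lem}\label{L:tail}
Let $k$ be a field. Then $P$ is a shift of $\cU$, and $\La$ is a $k$-homology sphere. Moreover $\Ext^*(F,F)=k[x]$ with $|x|=n$, and $\Hom(\cF,\cF)\cong k$.
\end{lem}

\begin{proof}
We have $P=W\otimes\cU$ for a finite-dimensional graded vector space $W$ in degrees $j+1,\dots,j+n$. By Verdier duality, $\Hom(F,k_B)=0$ implies $\Hom(k_B,F)=0$. So $u$ acts invertibly on $\Ext^*(\cU,F)$. In very negative degrees this group agrees with $\Ext^*(\cU,P)$, because $\cF$ is bounded. Therefore
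\[\Ext^*(P,F)\cong\End(W)\otimes k[u^{\pm1}].\]
For $i\gg0$ we have $\Ext^i(\cF,F)=0$, so composition with $\iota$ is an isomorphism $\Ext^i(F,F)\to\Ext^i(P,F)$.

Take $i$ divisible by $2n$. By \eqref{E:QH} the left side has dimension $1$, while the right side has dimension $\sum_a(\dim W_a)^2$. Hence $\dim W=1$. It follows that $\Ext^i(F,F)$ vanishes for large $i$ not divisible by $n$. By \eqref{E:QH} again, $\La$ is a $k$-homology sphere.

Let $x$ generate $\Ext^n(F,F)$. Composition with $x$ is an endomorphism of $\Ext^*(P,F)=k[u^{\pm1}]\iota$ commuting with $u$. It is nonzero, since $xt^a\iota\ne0$ for large $a$, and so it is invertible. Thus all powers of $x$ are nonzero, $\Ext^*(F,F)=k[x]$, and composition with $\iota$ identifies this ring with $k[u^{-1}]\iota$. Since $\Hom(F,P)=0$, the complex $\Hom(\cF,\cF)$ is the fibre of
\[\Hom(F,F)\oplus\Hom(P,P)\to\Hom(P,F).\]
On cohomology this map is $k[u^{-1}]\oplus k[u]\to k[u^{\pm1}]$, which is onto with kernel $k$.
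\end{proof}

\subsection{Proof of Theorem \ref{T:sheaf}.}
Taking $k=\mathbb{F}_2$ shows that $L$ is an $\mathbb{F}_2$-homology sphere, hence spin. So Lemma \ref{L:tail} holds over every field.

The class $x^2$ is a nonzero multiple of $t$. By \eqref{E:QH}, it acts bijectively on $\Ext^*(F,F_E)$ from degree $0$ to $2n$ and from degree $n$ to $3n$. Hence $x$ acts bijectively from degree $0$ to $n$. In other words, the cup product with the orientation class is an isomorphism $H^0(\La;E)\to H^n(\La;E)$.

Take $E=k[\pi_1\La]$. The target is then $k$, so $E$ has nonzero invariants and $\pi_1\La$ is finite. The map is multiplication by the order of $\pi_1\La$. It is invertible in every characteristic, so $\pi_1\La=1$. Thus $\La$ is a homotopy sphere.

Now form \eqref{E:tail} over $\Z$. By uniqueness, $F\otimes k$ is the corresponding sheaf over any field $k$. Lemma \ref{L:tail} and universal coefficients show that the homology of $F$ is torsion free in high degrees and that $P$ is a shift of $\cU$. So \eqref{E:tail} commutes with passage to any field. The perfect complex $\Hom(\cF,\cF)$ becomes $k$ over every field $k$, so it is $\Z$. Finally, $\Gamma(B;F)=0$, so $\Gamma(B;\cF)$ is a shift of $\Gamma(B;\cU)=\Z[-n-1]$. \qed

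\section{Generating functions.}\label{S:gf}

\subsection{Setting.}
Let $M$ be a closed manifold. We identify $J^1M$ with the set of covectors $p\,dx-dz$ in $S^*(M\times\R)$. For a sheaf $X$ microsupported there, the restrictions $X_z$ to $M\times\{z\}$ come with maps $X_z\to X_{z'}$ for $z\le z'$. If the level $z=a$ misses the front, we write $X/X_a$ for the sheaf on $\{z>a\}$ obtained by taking the cone of $X_a\to X$.

All functions $G$ on $M\times\R^N$ will be \emph{linear at infinity}, that is, equal to the first coordinate of $\R^N$ outside a compact set. If the fibrewise gradient $\nabla G$ vanishes transversely, its zero set maps to $J^1M$ by $(x,\partial_xG,G)$, and we say that $G$ generates this Legendrian. Let $\cS(G)$ be the sheaf over $\Sp$ whose stalk at $(x,z)$ is the reduced suspension spectrum of $\{G_x<z\}$. It has compact support, and it is simple along the Legendrian when the latter is embedded.

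We recall three standard facts, see \cite{Ch,ACGK}.
\begin{enumerate}
\item $G$ can be stabilized by a nondegenerate quadratic form and made linear at infinity again. This only shifts $\cS(G)$.
\item After stabilization, $G$ follows any compactly supported contact isotopy. By (a), $\cS(G)$ is carried along.
\item If a closed Legendrian $\La$ has null-homotopic stable Gauss map, then it has a \emph{local} generating function $f$, defined only near its critical set (Giroux, Latour). From $f$ one obtains a family $G_\lambda$, $-1\le\lambda\le\eps$, linear at infinity, by introducing a birth of two critical points in an extra variable. It generates nothing for $\lambda<0$, and $\La\cup(\La-\lambda)$ for $\lambda>0$. Here $\La-\lambda$ is the translate of $\La$ in the $z$-direction.
\end{enumerate}
If a sheaf $X$ over $\Sp$ is simple along $\La$, then $\ell(f,X)=\muhom(\cS(G_\eps),X)|_\La$ is a local system of sphere spectra on $\La$.

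\subsection{Realization of sheaves.}

\begin{prop}\label{P:real}
Let $\La\subset\{z>0\}\subset J^1M$ have a local generating function $f$. Let $X$ be a sheaf over $\Sp$, simple along $\La$ and zero for $z\le0$. Suppose $\ell(f,X)$ is a shift of the constant local system. Then there is a function $G$ with fibrewise regular value $0$ such that:
\begin{itemize}
\item[i.] its critical points with positive values generate $\La$;
\item[ii.] $\cS(G)/\cS(G)_0\cong X[j]$ for some $j$.
\end{itemize}
In particular $\cS(G)_0\cong X_z[j-1]$ for $z\gg0$.
\end{prop}

\begin{proof}
We suppress shifts. By (2) we may assume that the Reeb chords of $\La$ are nondegenerate and have distinct lengths. Call a number $s>0$ which is not such a length \emph{good} if there are a function $G$ generating $\La\cup(\La-s)$ and a map $\varphi:\cS(G)\to X$ whose cone has no microsupport on $\La$.

It suffices to show that large $s$ are good. Indeed, $\La-s$ then lies below $z=0$. The induced map $\cS(G)/\cS(G)_0\to X$ has a locally constant cone which vanishes near $z=0$, so it is an isomorphism.

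\smallskip\noindent\textbf{Step 1. Small $s$.}
Let $\delta>0$ be small. As $\lambda$ varies, the microsupport of $T_\delta\cS(G_\lambda)$ stays in the translates $\La-c$ with $\delta\le c\le\delta+\eps$, and these miss $\La$. Since $\cS(G_{-1})=0$, fact (b) gives $\Hom(T_\delta\cS(G_\eps),X)=0$. By (c), a trivializing section of $\ell(f,X)$ comes from a map $\varphi$. So $\eps$ is good.

Between consecutive chord lengths, $\La-s$ moves by a contact isotopy supported away from $\La$. Goodness is then preserved, by (2) and (a). It remains to pass a chord length $s_0$.

\smallskip\noindent\textbf{Step 2. The local model.}
At $s=s_0$ the two copies meet at one point, where their tangent planes are transverse in the contact hyperplane. The linear symplectic group is transitive on such pairs of planes. We may therefore transport all the data by a contact isotopy, to be undone afterwards, and reach the following situation.

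In a small box $U\times(a,b)$, with $U$ a ball centred at $x=0$, the front has just two sheets. The fixed copy is $z=0$. The moving copy is the graph of a function with a nondegenerate minimum at $x=0$. Up to isotopies supported away from the fixed copy, crossing $s_0$ replaces this function $h^->0$ by a function $h^+\le h^-$. The two agree near $\partial U$, and $h^+(0)<0$.

Let $(G^-,\varphi)$ be the data before the crossing. Over $U$, the function $G^-$ has two nondegenerate critical points with values in $(a,b)$. These are $p_1$, of index $i_1$ and value $h^-$, and $p_2$, of index $i_2$ and value $0$. Write $\Omega_c=\{G^-_0\le c\}$ for the sublevel sets over $x=0$. Stably there is a cofibre sequence
\[S^{i_2}\to\Omega_b/\Omega_a\to S^{i_1}.\]
The map $\Omega_b/\Omega_a\to X_b/X_a$ induced by $\varphi$ is an equivalence on $S^{i_2}$. Its fibre is therefore a stable section $\sigma:S^{i_1}\to\Omega_b/\Omega_a$ with $\varphi\sigma=0$.

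\smallskip\noindent\textbf{Step 3. Realizing $\sigma$ by a descending disk.}
Stabilize so that all indices, counted with or without nullity, lie in an interval $[d-d_0,d]$ with $d_0\ll d\ll N$. The sublevel sets are then highly connected and we are in the stable range. So $\sigma$ is an element of $\pi_{i_1}(\Omega_b,\Omega_a)$.

Choose $0<c<h^-(0)$. The image of $\sigma$ in $\pi_{i_1}(\Omega_b,\Omega_c)$ is the class of the descending disk of $p_1$. Hence there is a homotopy in $\Omega_c$ from the attaching sphere of $p_1$ into $\Omega_a$ which, together with this disk, represents $\sigma$.

Each regular level includes into its sublevel set by an $(N-d-1)$-connected map. So the homotopy can be pushed into the level $c$, and by general position it can be made to end off the belt sphere of $p_2$. Since $N\gg d$, it can be taken to be an isotopy. Realize this isotopy by changing the gradient-like vector field near the level $c$. No trajectory then joins $p_1$ to $p_2$, and the descending disk of $p_1$, continued to the level $a$, represents $\sigma$. The two critical values are distinct over the ball $U$, so this choice of vector field extends over $U$.

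\smallskip\noindent\textbf{Step 4. Crossing.}
By the usual rearrangement of critical points, lower the value of $p_1$ to $h^+$, keeping the vector field. This gives $G^+\le G^-$, which generates the Legendrian after the crossing. In the box, the descending disks give compatible splittings
\[\cS(G^\pm)/\cS(G^\pm)_a\cong\Sp_{\{z>h^\pm\}}[i_1]\oplus\Sp_{\{z>0\}}[i_2].\]
So the cone of $\cS(G^-)\to\cS(G^+)$ is $\Sp_R[i_1]$, where $R=\{h^+<z\le h^-\}$.

The obstruction to extending $\varphi$ to $\cS(G^+)$ is a map $\Sp_R[i_1-1]\to X$. In the box, $R$ is the difference of two contractible open sets, so $\Sp_R$ has no maps to constant sheaves. The obstruction may therefore be computed in $X/X_a$. There it factors through the restriction of $\varphi$ to $\Sp_{\{z>h^-\}}[i_1]$, which is $\varphi\sigma=0$. So $\varphi$ extends.

The microsupport of the cone of the extension is a union of components of the Legendrian. It misses the fixed copy outside the box, hence everywhere. Thus values of $s$ just above $s_0$ are good.
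\end{proof}

\subsection{A finiteness statement.}
Let $\cP$ be the space of functions on $\R^N$ which are linear at infinity and have regular value $0$.

\begin{lem}\label{L:finite}
Let $n\equiv3\pmod4$, and let $G,G':S^n\to\cP$ be two families. Suppose that $\cS(G)_0\cong\xi\otimes\cS(G')_0$ for a local system $\xi$ of sphere spectra. After stabilizations, $G$ and $G'$ lie in the same component of $\cP$, and for a suitable path between their base points, $[G]-[G']\in\pi_n\cP$ has finite order.
\end{lem}

\begin{proof}
We follow Waldhausen's analysis of the space of tubes \cite{Wa}. Passing from a function to its sublevel set $\Omega=\{G\le0\}$ is a map with convex fibres. So $\cP$ is equivalent to the space of domains in $\R^N$ that equal a half-space outside a compact set. Stabilize so that $\xi$ has rank zero and the domains in both families are half-spaces with handles of indices in $[d-d_0,d]$, where $d_0+n\ll d\ll N$.

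Below, all maps are the inclusion outside a compact set. Let $E$ be the space of embeddings $\Omega\to\R^N$, and let $\mathcal{D}$ be the diffeomorphism group of $\Omega$. Let $\mathcal{E}\supset\mathcal{D}$ be the monoid of self-embeddings that are homotopy equivalences. The homotopy quotient $E/\!/\mathcal{D}$ is a union of components of $\cP$, and there are maps
\[E/\!/\mathcal{D}\to E/\!/\mathcal{E}\to B\Aut(\Sigma^\infty\Omega).\]

Since $d\ll N$, general position identifies embeddings of $\Omega$ with tangential bundle maps in the relevant degrees. The tangential data cancel in $E/\!/\mathcal{E}$. Together with the suspension theorem, this shows that the second map is $(n+2)$-connected.

The fibre of the first map is the space of compactly supported h-cobordisms on the highly connected manifold $\partial\Omega$. By stability \cite{Ig}, it agrees in our range with the stable h-cobordism space of a point. The latter is connected, and its $\pi_n$ is finitely generated of the same rank as $K_{n+1}(\Z)$ \cite{Wa}. This rank is zero \cite{Bo}.

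Any homotopy equivalence between two such domains is likewise represented by an embedding whose complement is an h-cobordism, and hence by a path in $\cP$. Choose the path representing the given equivalence over the base point. The image of $[G]-[G']$ in $\pi_nB\Aut(\Sigma^\infty\Omega)$ then comes from the class of $\xi$ in the finite group $\pi_{n-1}^s$. The map on $\pi_n$ has finite kernel, so the lemma follows.
\end{proof}

\section{Framed bordism.}\label{S:framed}

\subsection{Statement.}
Consider a smooth family over $S^n$ of compact domains $\Omega_x\subset\R^N$ with base points. Let $v$ be a generic fibrewise vector field pointing outwards along the boundary. Its zero set is a framed $n$-manifold, with a class $e\in\pi_n^s$.

\begin{prop}\label{P:framed}
Let $n\ge6$. Suppose that the family of reduced suspension spectra of the $\Omega_x$ is $\xi\otimes Y$, where:
\begin{itemize}
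\item $\xi$ is a local system of sphere spectra of rank zero;
\item $Y$ is the cone of a family of maps between two fixed finite spectra, and $\chi(Y)=\pm1$.
\end{itemize}
If $n\equiv3\pmod4$, then $e=0$. If $n$ is even, then $e$ lies in the image of the $J$-homomorphism.
\end{prop}

The proof shows that, up to sign, $e$ is fixed by a certain operation on $\pi_n^s$, and that this operation is nilpotent on the classes that $K$-theory does not detect.

\subsection{An equivariant trace.}
Let $\Nm$ be the norm functor from spectra to $C_2$-spectra, so $\Nm Y=Y\otimes Y$ with the swap action. The generator of $C_2$ gives a natural monoidal automorphism $\tau$ of every $C_2$-spectrum.

The space $\End_{C_2}(\Sp)$ is the group completion of the groupoid of finite $C_2$-sets. Passing to the set of free orbits defines a map $q:\End_{C_2}(\Sp)\to\End(\Sp)=\Omega^\infty\Sp$. Put $\lambda=q\circ\Nm$. This self-map of $\Omega^\infty\Sp$ takes a finite set to its set of two-element subsets. It satisfies
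\begin{equation}\label{E:add}
\lambda(x+y)=\lambda(x)+\lambda(y)+xy .
\end{equation}

For a local system $Z$ of finite spectra on $S^n$, let $\chi(Z)\in\pi^0(S^n)$ be the trace of the identity. Let $\theta(Z)\in\pi^0_{C_2}(S^n)$ be the trace of $\tau$ on $\Nm Z$. We regard $\pi^0$ as a subring of $\pi^0_{C_2}$ through trivial actions. Write $\chi(\xi)=1+\beta$ with $\beta\in\pi_n^s$.

\begin{lem}\label{L:trace}
Under the assumptions of Proposition \ref{P:framed}, we have $e=\beta$, $2\beta=0$ and $\lambda(\beta)=\beta$. Moreover $\beta$ maps to zero in $K_n(\Z)$.
\end{lem}

\begin{proof}
Both $\chi$ and $\theta$ are multiplicative. Both are also additive on cofibre sequences $Z'\to Z\to Z''$. For $\theta$, note that $\Nm Z$ is filtered with quotients $\Nm Z'$, $(C_2)_+\otimes Z'\otimes Z''$ and $\Nm Z''$. Traces are additive \cite{May2}, and $\tau$ has trace zero on the middle term. It follows that $\theta(Y)=\chi(Y)$ is the constant $\pm1$.

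By the fibrewise Lefschetz--Hopf theorem \cite{MS}, traces are fixed point indices. For small $\delta>0$, the self-map $\psi=\mathrm{id}-\delta v$ of $\Omega$ is homotopic to the identity. So $\chi(\Omega_+)$ is the class of the zero set of $v$, and $e=\pm\beta$. Dual objects have equal Euler characteristics, so $\chi(\xi)^2=1$ and $2\beta=0$.

The swap on $\Omega\times\Omega$ is equivariantly homotopic to $(y,y')\mapsto(\psi y',\psi y)$. Subtract this map from the identity. The symmetric and antisymmetric parts of the difference are
\[\delta\bigl(v(y)+v(y')\bigr)\quad\text{and}\quad2(y-y')-\delta\bigl(v(y)-v(y')\bigr).\]
The second vanishes only on the diagonal. Near the diagonal, the pair is homotopic to the product of $v$ with the identity of the antidiagonal. Thus $\theta(\Omega_+)=\chi(\Omega_+)$, and consequently
\begin{equation}\label{E:theta}
\theta(\xi)=\chi(\xi).
\end{equation}

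Since $\Nm\xi$ is invertible, $\tau$ acts on it by a unit $1+\gamma$ with $\gamma\in\pi_n^{C_2}(\Sp)$. Hence $\theta(\xi)=(1+\gamma)\,\Nm(1+\beta)$.

We claim that $q(\gamma)=0$. Conjugation by $\tau$ defines a loop of self-maps of $\End_{C_2}(\Sp)$, based at the identity. Trivialize $\Nm\xi$ on the two hemispheres. Then $\gamma$ is, up to sign, the class swept out under this loop by the clutching function $S^{n-1}\to\End_{C_2}(\Sp)$. In terms of finite $C_2$-sets, the loop is induced by their natural automorphism $\tau$. This automorphism is the identity on the set of orbits. So $q$ is constant along the loop, and the claim follows.

Products of reduced classes on $S^n$ vanish. Applying $q$ to \eqref{E:theta} therefore gives $\lambda(1+\beta)=0$. By \eqref{E:add}, $\lambda(\beta)=-\beta=\beta$.

Finally we use the smooth index theorem of Dwyer--Weiss--Williams \cite[\S8]{DWW}. For a smooth bundle of compact manifolds, it identifies the image of $\chi(\Omega_+)$ under the unit $\Sp\to K(\Z)$ with the class of the family of fibrewise chain complexes. Here that family is an iterated extension of constant families, so its class is constant.
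\end{proof}

\subsection{Fixed points of the operation.}
Work at the prime $2$. Let $j$ be the connective image of $J$ spectrum, the fibre of $\psi^3-1:ko\to bspin$. The localization $\Sp\to\Sp_{K(1)}$ factors through $j$.

\begin{lem}\label{L:fixed}
Let $\beta\in\pi_n^s$, $n>0$, be $2$-primary. If $\lambda(\beta)=\beta$ and $\beta$ maps to zero in $\pi_nj$, then $\beta=0$.
\end{lem}

\begin{proof}
Let $Z$ be the $2$-localization of the zero component of $\Omega^\infty\Sp$. For a finite $2$-group $\Pi$, the Segal conjecture \cite{Ca} identifies $[B\Pi,Z]$ with the augmentation ideal of the $2$-adic Burnside ring of $\Pi$. An element $x$ of this ideal is determined by its numbers of fixed points $x^H\in2\Z_2$, $H\le\Pi$.

A two-element subset fixed by $H$ consists of two fixed points or of one orbit of size two. If $H$ has $2^\rho-1$ subgroups $K$ of index two, this gives
\begin{equation}\label{E:marks}
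(\lambda x)^H=\tfrac12\Bigl((x^H)^2-2^\rho x^H+\sum_Kx^K\Bigr).
\end{equation}
The formula extends from $\Pi$-sets to all $x$ by \eqref{E:add} and continuity. Let $\cK\subset[B\Pi,Z]$ be the compact subgroup of classes that vanish in $\Sp_{K(1)}^0(B\Pi)$.

\smallskip\noindent\textbf{Step 1. $\lambda\cK\subset\cK$.}
By the tom Dieck splitting, $\Nm x=x+y$, where the free part $y$ takes values in $\Sp_{hC_2}$. Map this equation to $(\Sp_{K(1)})^{hC_2}$. There $\Nm x$ becomes the total power operation applied to the image of $x$. So for $x\in\cK$ both $\Nm x$ and $x$ vanish, and hence so does $y$. By $K(1)$-local Tate vanishing \cite{HS}, the map $\Sp_{hC_2}\to(\Sp_{K(1)})^{hC_2}$ is a $K(1)$-localization. Hence $\lambda x=q(y)$ vanishes $K(1)$-locally.

\smallskip\noindent\textbf{Step 2. The sets $\lambda^a\cK$ shrink to $0$.}
By compactness, $\lambda$ maps $\cK_\infty=\bigcap_a\lambda^a\cK$ onto itself. Suppose $\cK_\infty\neq\{0\}$. Let $H$ be a minimal subgroup for which $x^H\neq0$ for some $x\in\cK_\infty$. Elements of $\cK$ vanish in complex $K$-theory, so they have zero character. Thus $H$ is not cyclic, and $\rho\ge2$.

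Let $x\in\cK_\infty$, and write $x^H=2y$ and $x|_H=\sum_Kn_K[H/K]$. We have $x^K=0$ for all proper subgroups $K$ of $H$. By M\"obius inversion, $n_K=0$ unless $K$ contains the Frattini subgroup of $H$. If it does, and has index $2^i$, then
\[n_K=(-1)^i\,2^{\binom i2-i+1}\,y .\]

We have $\pi_0\Sp_{K(1)}=\Z_2[\epsilon]/(2\epsilon,\epsilon^2)$. Integration over $BH$ is an additive map $\Sp^0_{K(1)}(BH)\to\pi_0\Sp_{K(1)}$. It takes $[H/K]$ to the $K(1)$-local cardinality of $BK$, which is $1+\epsilon\log_2|K|$ by Carmeli--Yuan \cite{CY}. Since $x\in\cK$, we get $\sum n_K=0$, and $\sum n_K\log_2|H:K|$ is even. The terms of the last sum with $i\neq1$ are even, and there are $2^\rho-1$ terms with $i=1$. So $y$ is even.

Now \eqref{E:marks} gives $(\lambda x)^H=x^H(y-2^{\rho-1})\in2x^H\Z_2$ for all $x\in\cK_\infty$. This contradicts the surjectivity of $\lambda$ on $\cK_\infty$.

\smallskip\noindent\textbf{Step 3. Conclusion.}
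The map of spaces $Z\to\Omega^\infty_0j$ has a section \cite[Ch.~V, VIII]{May1}. Subtract the resulting projection from the identity. This gives a self-map $c$ of $Z$ which is null after composition with $Z\to\Omega^\infty\Sp_{K(1)}$, and which satisfies $c(\beta)=\beta$.

By the Barratt--Priddy--Quillen theorem and the transfer, the stable class of $\beta:S^n\to Z$ factors $2$-locally through a finite skeleton of $B\Pi$, where $\Pi$ is a Sylow $2$-subgroup of a large symmetric group. The restriction of $c$ to $B\Pi$ lies in $\cK$. By Step 2, the cohomotopy class $\lambda^a\circ c$ vanishes on that skeleton for large $a$. Hence $\beta=\lambda^ac(\beta)=0$.
\end{proof}

\subsection{Proof of Proposition \ref{P:framed}.}
We use the structure of $\pi_nj$ \cite{Ad,May1}. It is zero for $n\equiv4,6\pmod8$. For $n\equiv2\pmod8$ it injects into $\pi_nko$, and the unit of $ko$ factors through $K(\Z)$. For $n\equiv3\pmod4$ it is detected by the real $e$-invariant, which factors through $K_n(\Z)$ \cite{Qu}. In all these cases Lemmas \ref{L:trace} and \ref{L:fixed} give $e=0$.

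For $n\equiv0\pmod8$, the image of $J$ is a group of order two that maps isomorphically to $\pi_nj$. Let $E$ be the vector bundle generating $\pi_nBO$. The generator of the image of $J$ is $\beta_0=\eta J(E)$, which is the reduced part of $\chi(S^E)$. Lemma \ref{L:trace} applies to a fibrewise tubular neighbourhood of the sphere bundle $S^E\subset S^n\times\R^N$, and gives $\lambda(\beta_0)=\beta_0$. One of $\beta$ and $\beta-\beta_0$ then satisfies the assumptions of Lemma \ref{L:fixed}. So $e$ is $0$ or $\beta_0$. \qed

\section{The signature.}\label{S:sign}

In this section $n+1=2m$ with $m$ even, and sheaves are constructible over $\R$.

\subsection{The signature of a sheaf.}
Let $M$ be a compact oriented $2m$-manifold. Call a sheaf $X$ on $M$ \emph{admissible} if it is locally constant near $\partial M$ and simple along a possibly empty union of homotopy spheres. Put $A=X^\vee\otimes X$. The trace pairing $A\otimes A\to\R_M$, $a\otimes b\mapsto\tr(ab)$, gives a symmetric form on $H^m(M,\partial M;A)$. Let $\sigma(M;X)$ be its signature.

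We have $A^\vee=\mathcal{H}om(X,X)$. By (c), the cone of $A\to A^\vee$ has the cohomology of the Legendrian, which vanishes in degrees $m-1$ and $m$. So $A$ satisfies Poincar\'e--Lefschetz duality in degree $m$. In particular, for closed $M$ the form is nondegenerate and lives on $\Ext^m(X,X)$.

\begin{lem}\label{L:sigma}
\begin{itemize}
\item[i.] $\sigma$ is additive under gluing along boundary components.
\item[ii.] Let $M$ be closed and let $X'\to X\to X''$ be a triangle of admissible sheaves, where $X'$ and $X''$ have disjoint microsupports. Then $\sigma(M;X)=\sigma(M;X')+\sigma(M;X'')$.
\item[iii.] $\sigma$ vanishes for locally constant sheaves on $D^{2m}$, $S^n\times[0,1]$ and $S^{2m}$.
\end{itemize}
\end{lem}

\begin{proof}
Point i is Novikov additivity. Its proof uses only the Mayer--Vietoris sequence, duality in degree $m$, and duality on the common boundary.

For ii, there is a filtration $I\to I'\to A$ with $I=X''^\vee\otimes X'$, $A/I'=X'^\vee\otimes X''$ and $I'/I=A'\oplus A''$. The trace pairs $I'$ with $A/I$. Since the microsupports are disjoint, it pairs $I$ perfectly with $A/I'$. So the cone of $A/I\to I'^\vee$ again has the cohomology of the Legendrian, and $H^m(A/I)$ is dual to $H^m(I')$. In the exact sequence
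\[H^m(I')\to H^m(A)\oplus H^m(A'\oplus A'')\to H^m(A/I),\]
the two maps are adjoint with respect to the difference of the two forms. The image of the first map is therefore its own orthogonal complement, and the two signatures agree.

In the first two cases of iii the form is zero. On $S^{2m}$, apply ii to the Postnikov filtration of the sheaf and use $H^m(S^{2m})=0$.
\end{proof}

\subsection{Cobordisms.}

\begin{lem}\label{L:cob}
Let $Z$ be a compact oriented $(2m+1)$-manifold. Let $X$ be a sheaf on $Z$ which is simple along an oriented Legendrian $W$, is a product near $\partial Z$, and is admissible on $\partial Z$. Then
\[\sum_i\epsilon_i\,\mathrm{sign}(W_i)=\pm\sigma(\partial Z;X),\]
where the $W_i$ are the components of $W$. The sign $\epsilon_i=\pm1$ is determined by the germ of $X$ and of the two orientations at any point of $W_i$.
\end{lem}

\begin{proof}
By (c) there is a triangle $A\to A^\vee\to C$ with $C=\pi_*\R_W$. The first map is self-dual. Comparing the triangle with its dual gives an isomorphism $\psi:C\to C^\vee[1]$, under which $A^\vee\to C$ is dual to $C\to A[1]$. Poincar\'e duality on $W$ gives a second isomorphism $C\to C^\vee[1]$. The two differ by an automorphism of $C$.

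The front projection is finite, so $C$ is an ordinary sheaf. Its stalk at a point has one basis vector for each preimage in $W$. Every branch contains nearby points where the projection is injective, and generization to such a point is the corresponding coordinate projection. It follows that every endomorphism of $C$ is multiplication by a locally constant function on $W$. Hence the form defined by $\psi$ on $H^m(W)$ is, on each component, a nonzero multiple of the intersection form.

Let $\epsilon_i$ be the sign of this multiple. The map $A^\vee\to C$ sends the identity of $X$ to the function $1$. So the composite of $\psi$ with this map determines $\psi$ locally, and $\epsilon_i$ depends only on the germs.

Since $H^{m-1}(\partial W)=H^m(\partial W)=0$, the triangle and the pair $(Z,\partial Z)$ give an exact sequence
\[H^m(Z;A^\vee)\to H^m(W)\oplus H^m(\partial Z;A)\to H^{m+1}(Z,\partial Z;A).\]
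The outer terms are dual. On each summand of the middle term, the two maps are adjoint up to sign. So the image of the first map is its own orthogonal complement, for the sum or the difference of the two forms. The formula follows.
\end{proof}

\section{Proof of the main statements.}\label{S:proof}

\subsection{Proof of Theorem \ref{T:leg}.}\ 

\smallskip\noindent\textbf{Step 1. Lifting to the sphere spectrum.}
Regard $\cF$ as a diagram of perfect complexes on the face poset of a triangulation adapted to the front. Lift it successively along the square-zero extensions $\tau_{\le i}\Sp\to\tau_{\le i-1}\Sp$, $i\ge1$. The obstructions lie in $\Ext^{i+2}(\cF,\cF\otimes\pi_i^s)$, and these groups vanish by \eqref{E:exc}. In the limit we obtain a sheaf of finite spectra whose tensor product with $\Z$ is $\cF$. Microstalks commute with this tensor product, so by the Hurewicz theorem the lift is simple along $\La$. We denote it again by $\cF$.

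\smallskip\noindent\textbf{Step 2. Moving $\La$ into a jet space.}
Contact isotopies preserve \eqref{E:exc}. Off the front, the Euler characteristic of the stalk of $\cF$ is locally constant, and it changes by one across a smooth sheet. Near a sheet separating the values $c$ and $c+1$, the two Legendrian Reidemeister moves of the first kind create regions with the values $c+2$ and $c-1$, respectively. Repeating these moves, we obtain a point $\infty$ off the front whose stalk $V$ has $\chi(V)=0$.

By a diffeotopy of $B$ fixing $\infty$, move the front into a tiny ball about the antipode $o$. Then apply $T_{\pi/2}$. The front now lies near the equator, and its conormals are nearly tangent to the meridians. Write $B\setminus\{\infty,o\}=S^n\times\R$, with $z$ increasing towards $o$ and with the front in $\{z>0\}$. Then $\La\subset J^1S^n$.

The stalk at $\infty$ is still $V$, and $\Gamma(B\setminus\{o\};\cF)=V$. Let $V'$ be the stalk at $o$. Then
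\[\pm1=\chi(\Gamma(B;\cF))=\chi(V)+(-1)^{n+1}\chi(V'),\]
so $\chi(V')=\pm1$. On $S^n\times\R$ put $X=\Cone(V\to\cF)$. This sheaf is simple along $\La$ and vanishes for $z\le0$. For $z\gg0$ it is the cone $Y$ of a family of maps $V\to V'$, parametrized by $S^n$. Up to sign, $\chi(Y)=\pm1$ is the signed count of the sheets over a generic point. So $\La\to S^n$ has degree $\pm1$ and is a homotopy equivalence.

\smallskip\noindent\textbf{Step 3. A generating function.}
The stable Gauss map of $\La$ is an element of $\pi_n(U/O)\cong\pi_{n-2}(O)$. This group is zero for $n\equiv0,4,6,7\pmod8$. For $n\equiv2,3\pmod8$ the $J$-homomorphism is injective on it \cite{Ad}, and the Gauss map is trivial by (e). So $\La$ has a local generating function $f$.

Since $\La\to S^n$ is a homotopy equivalence, there is a local system $\xi$ of sphere spectra of rank zero on $S^n$ such that $\ell(f,\xi\otimes X)$ is constant. Proposition \ref{P:real} gives a family $G:S^n\to\cP$ with
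\[\cS(G)/\cS(G)_0\cong\xi\otimes X[j],\qquad\cS(G)_0\cong\xi\otimes Y[j-1].\]
The zero set of $\nabla G$ consists of $\La$, where $G>0$, and of a manifold $\La'$, where $G<0$. Both are framed by $\nabla G$. Their union is framed null-bordant, because $\nabla G$ is constant at infinity.

\smallskip\noindent\textbf{Step 4. The framed bordism class.}
Intersect $\{G_x\le0\}$ with a large ball and round the corner. In the region where everything is independent of $x$, change $\nabla G$ to an outward pointing field with one additional zero. The resulting zero set is the union of $\La'$ and a trivially framed sphere. Proposition \ref{P:framed} therefore applies to the class $[\La']=-[\La]\in\pi_n^s$.

If $n$ is even, this class lies in the image of $J$. So $\La\in bP_{n+1}=0$ \cite{KM}, and the proof is complete.

If $n=2m-1\equiv3\pmod4$, the class is zero. So $\La$, with its framing, bounds a framed manifold $W_0$. By \cite{KM} it remains to prove that $\mathrm{sign}(W_0)=0$.

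\smallskip\noindent\textbf{Step 5. A model with the same behaviour at infinity.}
Filter $V$ and $V'$ by subspectra $V_i$ and $V'_i$, adding one cell at a time. Let $X^0$ be the sheaf on $S^n\times\R$ which vanishes for $z\le0$ and whose values on successive horizontal strips are
\[0,\ V'_1,\ V'_2,\ \dots,\ V',\ \Cone(V_1\to V'),\ \Cone(V_2\to V'),\ \dots,\ Y.\]
It is simple along a union of translates of the zero section. Apply Proposition \ref{P:real}, using constant quadratic forms of the appropriate indices as the local generating function. We obtain a family $G^0$ realizing $X^0$. The framing that $\nabla G^0$ gives to each of these spheres is determined by the negative bundle of the Hessian. Since $\pi_nBO=0$, it extends over a disk.

Now pass to real coefficients, over which $\xi$ is trivial. Glue $X$ to the reflection of $X^0$ along their common value $Y$, and extend by zero to the two poles. This gives an admissible sheaf $X^\sharp$ on $B$. We claim that
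\begin{equation}\label{E:sharp}
\sigma(B;X^\sharp)=0 .
\end{equation}

By construction $X^\sharp=\Cone(\mathcal{V}\to\cF')$, for the following two sheaves. The sheaf $\mathcal{V}$ equals $V$ from $\infty$ up to the gluing sphere, and then decreases through the $V_i$ to $0$. The sheaf $\cF'$ equals $\cF$ except near $o$, where it decreases through the $V'_i$ to $0$.

Both $\mathcal{V}$ and the cone of $\cF'\to\cF$ are iterated extensions of shifted constant sheaves on round disks. The boundaries of these disks are disjoint from each other and from the front of $\La$. Each such sheaf has $\Ext^m=0$, and so does $\cF$, by \eqref{E:exc}. Point ii of Lemma \ref{L:sigma} now gives \eqref{E:sharp}.

\smallskip\noindent\textbf{Step 6. The signature of $W_0$.}
By Lemma \ref{L:finite}, after stabilization the class $[G]-[G^0]\in\pi_n\cP$ has some finite order $r$. Take $r$ copies of $S^n\times[0,1]$, remove a ball from each, and glue them to a sphere $S^{n+1}$ with $r$ holes. Call the result $M$. It is a sphere with $2r$ holes.

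Put the families $G$ and $G^0$ on the two ends of each cylinder. They extend over the punctured cylinder, with the class $[G]-[G^0]$ on the boundary of the removed ball. By the choice of $r$, they extend to a smooth family $\widehat G:M\to\cP$. We take it to be generic and a product near $\partial M$.

The critical points of $\widehat G$ with positive values form an embedded Legendrian $W\subset J^1M$. It is a framed manifold. Its boundary consists of $r$ identical copies of $\La$ and of spheres that bound framed disks. For large $z_0$, the sheaf
\[\widehat X=\R\otimes\cS(\widehat G)/\cS(\widehat G)_0\]
on $Z=M\times[0,z_0]$ is simple along $W$. It is locally constant near the corners of $Z$, which we round.

We compute $\sigma(\partial Z;\widehat X)$ by Lemma \ref{L:sigma}. The sheaf is zero on $M\times\{0\}$. The sides contribute $\pm r\sigma(B;X^\sharp)$, which is zero by \eqref{E:sharp}. On $M\times\{z_0\}$ the sheaf is locally constant. It is trivial on the boundaries of the removed balls, because its class there has finite order and the coefficients are real. Cutting along these spheres and capping with disks leaves cylinders and a sphere, which contribute zero. Thus $\sigma(\partial Z;\widehat X)=0$.

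A closed framed manifold of positive dimension has signature zero. So the components of $W$ that contain no copy of $\La$ have signature zero. Let $W'$ be the union of the other components. The data near the $r$ copies of $\La$ are identical, so all components of $W'$ have the same sign $\epsilon_i$ in Lemma \ref{L:cob}. Hence $\mathrm{sign}(W')=0$.

Finally, close up $W'$ with $r$ copies of $W_0$ and with disks. The result is a closed framed manifold, so $r\cdot\mathrm{sign}(W_0)=\pm\mathrm{sign}(W')=0$. \qed

\subsection{Proof of Theorem \ref{T:main}.}
For $n=2$ this is the classification of surfaces. For $n\ge3$, Theorem \ref{T:sheaf} shows that $L\cong\La$ is a homotopy sphere. Point i follows from the Poincar\'e conjecture (Smale, Freedman, Perelman), and so does point ii for $n=3$. For $n\ge6$, point ii follows from Theorems \ref{T:sheaf} and \ref{T:leg}. \qed

\section{Applications and further questions.}\label{S:appl}

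\subsection{Fano manifolds.}

\begin{cor}
Let $M$ be a Fano manifold of complex dimension $n\ge2$, with a K\"ahler form in the class $c_1(M)$. Let $L\subset M$ be a Lagrangian with $H_1(L;\Z)=0$. Then the minimal Maslov number of $L$ is at most $2n$. If it equals $2n$, then $M$ is a quadric and $L$ is homeomorphic to $S^n$. If moreover $n\ne4$ and $n\not\equiv1\pmod4$, then $L$ is diffeomorphic to $S^n$.
\end{cor}

\begin{proof}
The minimal Maslov number is twice the Fano index of $M$. If the index is at least $n$, then $M$ is $\mathbb{C}P^n$ or a quadric \cite{KO}, and by Moser's argument the form is standard up to scale. Projective space contains no Lagrangian with $H_1(L;\Z)=0$ \cite{Se}. Now apply Theorem \ref{T:main}.
\end{proof}

\subsection{Hypersurfaces of the round sphere.}

\begin{cor}
Let $n\ge2$, $n\ne4$ and $n\not\equiv1\pmod4$. Let $\Sigma^n$ be a closed connected manifold with $H_1(\Sigma;\Z)=0$ which is not diffeomorphic to $S^n$. Then, for every cooriented immersion $\Sigma\to S^{n+1}$, two distinct points of $\Sigma$ have the same oriented normal great circle.
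\end{cor}

\begin{proof}
The quadric is the space of oriented great circles, and the normal circles define a Lagrangian immersion $\Sigma\to Q$. By Theorem \ref{T:main}, it is not injective.
\end{proof}

This applies to every exotic sphere in these dimensions. Such spheres do immerse in $S^{n+1}$, since they are stably parallelizable.

\subsection{Further questions.}
For $n\equiv1\pmod4$ two additional invariants appear. The Gauss map takes values in $\pi_n(U/O)=\Z$, and the signature is replaced by the Kervaire invariant. We have not shown that either vanishes.

It would also be interesting to adapt the method to the question in \cite[\S6.2.5]{BC} of whether a Lagrangian in $\mathbb{C}P^n$ with $2H_1(L;\Z)=0$ must be diffeomorphic to $\R P^n$.

\end{document}
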